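\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}[thma]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Int}{int}

\title{Kernels of characters and tameness at infinity:\\ a group of type F without a $\cZ$-boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finite aspherical $2$-complex whose fundamental group has no $\cZ$-structure, not even a weak one, is not tame combable, and is not quasi-simply filtered. This answers Bestvina's question whether every group of type F has a boundary, as well as questions going back to Brick, Stallings, Mihalik and Tschantz. The group is linear over $\ZZ$. It is the kernel of a character $\chi$ of a CAT(0) cubical group $G$ with $\pm\chi\in\Sigma^m(G)$ for all $m$. In every dimension $n\ge4$ we obtain a closed aspherical manifold whose fundamental group fails the same tameness conditions.
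\end{abstract}

\tableofcontents

\section{Introduction}

The finiteness properties of a group are detected by filtrations. By Brown's criterion \cite{Bro87}, the stages of the filtration need only be \emph{essentially} highly connected: spheres in one stage must bound in a later one. Abels--Tiemeyer \cite{AT97} turned this into a definition for locally compact groups, and Bux--Hartmann--Quintanilha \cite{BHQ24} built a $\Sigma$-theory on it. As in the discrete theory \cite{BR88,Ren88}, the purpose is to pass finiteness properties from a group to kernels of its characters.

How much geometry do finiteness properties force? Three versions of this question date from the 1990s. The terms are defined in Section~\ref{sec:recap}.
\begin{enumerate}
\item Does every group of type F admit a $\cZ$-structure, that is, a boundary resembling those of hyperbolic and CAT(0) groups? This was asked by Bestvina \cite{Bes96}; see \cite{Gui14,Gui16} for the version with weak $\cZ$-structures.
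\item Is every finitely presented group tame combable? Equivalently, do complements of finite subcomplexes in a Cayley $2$-complex have finitely generated fundamental groups? This goes back to Mihalik--Tschantz \cite{MT97}.
\item Is every finitely presented group quasi-simply filtered (QSF)? The filtration of a Cayley $2$-complex by finite subcomplexes is essentially simply connected, and QSF is a weak way of asking for stages that are actually simply connected. This goes back to Brick, Mihalik and Stallings \cite{BrM95,Sta93}.
\end{enumerate}

Positive answers are known for many classes. Torsion-free hyperbolic and CAT(0) groups have $\cZ$-structures \cite{BeM91,Bes96}, and an extension of two nontrivial groups of type F has a weak one \cite{Gui14}. Asynchronously automatic and semihyperbolic groups are tame combable \cite{MT97}. The class of QSF groups contains one-relator groups and is closed under amalgamation over finitely generated subgroups \cite{BrM95}; see \cite{FO10} for more. To our knowledge, no counterexample to any of the three questions was known. We show that a single kernel of a character answers all of them.

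\begin{thma}\label{thma:main}
There are a group $G$, acting freely and cocompactly on a $3$-dimensional CAT(0) cube complex, and an epimorphism $\chi:G\to\ZZ$ whose kernel $N$ has the following properties.
\begin{enumerate}
\item $N$ acts freely and cocompactly on a contractible $2$-complex $E$. In particular $N$ is of type F, and $\pm\chi\in\Sigma^m(G)$ for all $m$.
\item There is a $2$-cell $\Delta$ of $E$ such that $\pi_1(E\setminus\Int\Delta)$ maps onto
\[
\Gamma=\langle \mu,x_0,x_1,x_2,\ldots\mid x_{k-1}=x_k\mu x_k^{-1}\ (k\ge1)\rangle,
\]
with $\partial\Delta$ mapping to $\mu$.
\item A subgroup of index $3$ in $G$ embeds in a finitely generated right-angled Artin group.
\end{enumerate}
\end{thma}
The three parts are established in Theorem~\ref{thm:contractible}, Theorem~\ref{thm:onto} and Proposition~\ref{prop:W}.

The group $\Gamma$ is locally free and not finitely generated. It is the normal closure of $\mu$, but no noncyclic finitely generated subgroup of $\Gamma$ is normally generated by a single element. These facts give our main consequence.

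\begin{thma}\label{thma:wild}
The group $N$ admits no weak $\cZ$-structure, and hence no $\cZ$-structure or $E\cZ$-structure. It is not tame combable and not QSF. The same holds for its subgroups of finite index, one of which lies in a right-angled Artin group.
\end{thma}
Theorem~\ref{thma:wild} follows from Theorem~\ref{thma:main} by the criterion in Theorem~\ref{thm:criterion}.

Po\'enaru \cite{Poe14} has announced that all finitely presented groups are QSF. Theorem~\ref{thma:wild} contradicts that announcement. We have not tried to locate the discrepancy in his argument.

Groups that have a finite complete rewriting system, or are almost convex, or are stackable, are all tame combable \cite{HM97,BH15}. Since right-angled Artin groups are linear over $\ZZ$, we also obtain the following.

\begin{cora}
There is a subgroup of some $\mathrm{GL}_d(\ZZ)$ with a finite $2$-dimensional classifying space that has no finite complete rewriting system and is neither stackable nor almost convex for any finite generating set.
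\end{cora}

Finally, we turn to manifolds. Davis's original closed aspherical manifolds that are not covered by Euclidean space \cite{Dav83} still have universal covers exhausted by compact contractible submanifolds. This can fail.

\begin{thma}\label{thma:manifold}
For every $n\ge4$ there is a closed aspherical PL $n$-manifold $\mathcal M$ such that:
\begin{enumerate}
\item some compact subset of $\widetilde{\mathcal M}$ lies in no compact simply connected subpolyhedron;
\item the complement of some compact contractible $n$-dimensional submanifold of $\widetilde{\mathcal M}$ is connected, and its fundamental group is not finitely generated;
\item $\pi_1(\mathcal M)$ admits no weak $\cZ$-structure, is not tame combable and is not QSF.
\end{enumerate}
\end{thma}
Theorem~\ref{thma:manifold} is the subject of Section~\ref{sec:manifolds}.

Several ingredients come from earlier work. The group $G$ is a graph-wreath product in the sense of Kropholler--Martino \cite{KM16}. We study $\chi$ with the Morse theory of Bestvina--Brady \cite{BB97}. Our descending cones are modeled on their sheets and shadows, and the detection of loops in a level set by projection to a vertex link is found in \cite{BB97} and in Leary's work \cite{Lea18}. The group $\Gamma$ imitates the linking in the Whitehead manifold. The new step is to assemble the links of all vertices on one line into a mapping telescope. The telescope is carried by a level set of $\chi$, and a single $2$-cell suffices to make it contractible.

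We make no claim about the separate question whether all finitely presented groups are semistable at infinity.

\section{Recap of the tameness conditions}\label{sec:recap}
We collect the definitions used below. All complexes are CW complexes.

\begin{dfn}[\cite{BrM95,MT97}]
Let $E$ be the universal cover of a finite connected complex.
\begin{itemize}
\item $E$ is \emph{QSF} if for every finite subcomplex $C\subseteq E$ there are a finite simply connected complex $K$ and a cellular map $f:K\to E$ that restricts to a homeomorphism $f^{-1}(C)\to C$.
\item $E$ has the \emph{Tucker property} if for every finite subcomplex $C\subseteq E$, each component of $E\setminus C$ has finitely generated fundamental group.
\end{itemize}
\end{dfn}
For the universal cover of a finite $2$-complex, each condition depends only on the fundamental group of that complex \cite{BrM95,MT97}. This defines both conditions for finitely presented groups. By \cite{MT97}, a group is \emph{tame combable} if and only if it has the Tucker property.

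A closed subset $\partial P$ of a compact absolute retract $P$ is a \emph{$\cZ$-set} if there is a homotopy $H_s:P\to P$ with $H_0=\mathrm{id}$ and $H_s(P)\cap\partial P=\emptyset$ for all $s>0$.

\begin{dfn}[\cite{Bes96,Dra06,Gui14}]
A \emph{weak $\cZ$-structure} on a torsion-free group consists of a compact absolute retract $P$, a $\cZ$-set $\partial P$, and a free, proper, cocompact action of the group on $P\setminus\partial P$.
\end{dfn}
A $\cZ$-structure also requires the translates of each compact set to form a null family. An $E\cZ$-structure \cite{FL05} further requires the action to extend to $P$. Unlike \cite{Bes96}, we do not assume that $P$ is finite-dimensional.

\section{A criterion for wildness}
Here we isolate one condition that rules out all three properties.

Let $B$ be a group and let $b\in B$ have infinite order. Put $\Gamma_k=B*\langle x_k\rangle$ with $\langle x_k\rangle\cong\ZZ$, for $k\ge0$. Let $\Gamma(B,b)$ be the direct limit of the homomorphisms $\Gamma_{k-1}\to\Gamma_k$ that are the identity on $B$ and send $x_{k-1}$ to $x_kbx_k^{-1}$. Comparing presentations gives
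\[
\Gamma=\Gamma(\langle\mu\rangle,\mu),\qquad \Gamma(B,b)=\Gamma*_{\mu=b}B.
\]

\begin{lem}\label{lem:Gamma}
\begin{enumerate}
\item $\Gamma(B,b)$ is the strictly increasing union of the $\Gamma_k$. In particular it is not finitely generated.
\item If $B\le H\le\Gamma_k$ and the normal closure of $B$ in $H$ is $H$, then $H=B$.
\end{enumerate}
\end{lem}
\begin{proof}
By the normal form in $\Gamma_k$, the subgroups $B$ and $x_kBx_k^{-1}$ generate their free product. As $b$ has infinite order, $\Gamma_{k-1}\to\Gamma_k$ is injective. Its image lies in the normal closure of $B$, which does not contain $x_k$. This proves claim~1.

By the Kurosh subgroup theorem, $H\cap B=B$ is a free factor of $H$, say $H=B*H'$. The quotient of $H$ by the normal closure of $B$ is $H'$. So $H'=1$, which is claim~2.
\end{proof}

From now on in this section, $E$ is the universal cover of a finite connected complex. A subcomplex is \emph{cofinite} if it contains all but finitely many cells of $E$.

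\begin{lem}\label{lem:cofinite}
Let $E_1\subseteq E_0$ be cofinite subcomplexes with $E_0$ connected. Suppose that the fundamental group of each component of $E_1$ maps into a finitely generated subgroup of $\pi_1(E_0)$. Then $\pi_1(E_0)$ is finitely generated.
\end{lem}
\begin{proof}
Since $E$ is connected, $E_1$ has finitely many components. The group $\pi_1(E_0)$ is generated by the images of their fundamental groups, after choosing base paths, together with at most one further element for each edge of $E_0$ outside $E_1$.
\end{proof}

\begin{dfn}
A \emph{wild decomposition} of $E$ consists of
\begin{itemize}
\item connected subcomplexes $E_0,C_0$ with $E=E_0\cup C_0$, such that $C_0$ is finite and $S=E_0\cap C_0$ is connected;
\item an epimorphism $\rho:\pi_1(E_0)\to\Gamma(B,b)$, for some pair $(B,b)$ as above, that maps the image of $\pi_1(S)$ onto $B$.
\end{itemize}
Here the base point is a vertex of $S$.
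\end{dfn}
A wild decomposition of $E$ restricts to one of its $2$-skeleton.

\begin{thm}\label{thm:criterion}
Suppose that $E$ has a wild decomposition. Then $E$ is not QSF and does not have the Tucker property. If $E$ is contractible, its group of deck transformations has no weak $\cZ$-structure.
\end{thm}
\begin{proof}
We begin with QSF. Choose a relatively compact open neighborhood $S'$ of $S$ that deformation retracts to $S$. The sets $E_0\cup S'$ and $C_0\cup S'$ are open and intersect in $S'$. There is a retraction $r:E_0\cup S'\to E_0$ sending $S'\cap C_0$ to $S$. Let $\gamma$ be a loop in $E_0$ with $\rho(\gamma)=x_0$, and let $C$ be a finite subcomplex containing $C_0$, $S'$ and $\gamma$.

Assume that $K$ is a finite simply connected complex and that $f:K\to E$ restricts to a homeomorphism $f^{-1}(C)\to C$. The open sets
\[
K_0=f^{-1}(E_0\cup S'),\qquad K_1=f^{-1}(C_0\cup S')
\]
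cover $K$. Their intersection is homeomorphic to $S'$, hence path connected, so they are path connected too. By van Kampen's theorem, $\pi_1(K_0)$ is the normal closure of the image of $\pi_1(S')$. Therefore
\[
H:=\rho\, r_*f_*\pi_1(K_0)
\]
contains $B$ and equals the normal closure of $B$ in $H$. The set $rf(K_0)$ lies in the compact set $(f(K)\cap E_0)\cup S$. So $H$ lies in a finitely generated subgroup of $\Gamma(B,b)$, and thus in some $\Gamma_k$. Lemma~\ref{lem:Gamma} gives $H=B$. But $\gamma$ lifts to a loop in $K_0$, so $x_0\in H$. This contradiction shows that $E$ is not QSF.

For the other two claims, note that $\pi_1(E_0)$ is not finitely generated, by Lemma~\ref{lem:Gamma}. If $E_1$ is a cofinite subcomplex disjoint from $C_0$, then $E_1\to E_0$ factors through $E\setminus C_0$. The Tucker property would therefore contradict Lemma~\ref{lem:cofinite}.

Finally, let $E$ be contractible and let $(P,\partial P)$ be a weak $\cZ$-structure on the deck group, with homotopy $H_s$. The space $P^\circ=P\setminus\partial P$ is a contractible, locally compact ANR. Its quotient is a compact aspherical ANR and so is homotopy equivalent to the quotient of $E$. Lifting gives proper maps $u:E\to P^\circ$ and $u':P^\circ\to E$, and a proper homotopy from $\mathrm{id}_E$ to $u'u$.

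Let $F\subseteq P^\circ$ be a compact neighborhood of the compact set $u'^{-1}(C_0)$. By compactness there is $\varepsilon>0$ such that $H_s(P\setminus\Int F)$ misses $u'^{-1}(C_0)$ for $0\le s\le\varepsilon$. Choose a cofinite subcomplex $E_1$ such that $u(E_1)$ misses $F$ and the track of $E_1$ under the proper homotopy misses $C_0$. As a map into $E_0$, the inclusion of $E_1$ is homotopic to $u'u$, and then to $u'H_\varepsilon u$. The image of the last map lies in the compact set $u'H_\varepsilon(P)\cap E_0$, hence in a finite subcomplex of $E_0$. This again contradicts Lemma~\ref{lem:cofinite}.
\end{proof}

\section{Definition of the group and basic properties}
We now construct $G$, its character and its cube complex.

Let $L$ be a wedge of two circles $\mu$ and $x$. Let $\psi:L\to L$ be a PL map that is the identity on $\mu$ and wraps $x$ along $x\mu x^{-1}$. Take copies $L_k$ of $L$ for $k\in\ZZ$, and let $M_k$ be the mapping cylinder of $\psi:L_{k-1}\to L_k$. Form the telescopes
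\[
\Lambda=\bigcup_{k\in\ZZ}M_k,\qquad \Lambda_+=\bigcup_{k\ge1}M_k,
\]
in which $M_k\cap M_{k+1}=L_k$. Let $\tau$ be the shift of $\Lambda$ with $\tau M_k=M_{k+1}$. Choose a $\tau$-invariant triangulation in which all $L_k$ and $M_k$ are subcomplexes, and subdivide it barycentrically. Then $\Lambda$ is a locally finite flag $2$-complex, and the $L_k$ and $M_k$ are finite full subcomplexes. Each inclusion $L_k\to M_k$ is a homotopy equivalence, so
\[
\pi_1(\Lambda_+)=\pi_1(\Lambda)=\varinjlim\pi_1(L_k)=\Gamma.
\]
We regard $\mu$ as an embedded circle in $L_0$.

\begin{lem}\label{lem:telescope}
Attaching a disk to $\Lambda_+$ along $\mu$ gives a contractible complex.
\end{lem}
\begin{proof}
Every $x_k$ is conjugate to $\mu$ in $\Gamma$, so the complex is simply connected. The homology of $\Lambda_+$ is the direct limit of the homology of the graphs $L_k$. On $H_1(L)=\ZZ\mu\oplus\ZZ x$, the map $\psi$ sends both generators to $\mu$. Hence $H_1(\Lambda_+)=\ZZ\mu$ and the higher homology vanishes. Attaching the disk therefore gives an acyclic complex.
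\end{proof}

Let $A$ be the right-angled Artin group of $\Lambda$. Its generators are the vertices of $\Lambda$, and adjacent vertices commute. Define
\[
G=A\rtimes\langle t\rangle,\qquad tvt^{-1}=\tau(v)\quad\text{for every vertex }v.
\]
Let $\chi:G\to\ZZ$ send $t$ and every $v$ to $1$, and put $N=\ker\chi$.

Let $X$ be the universal cover of the Salvetti complex of $A$. We recall its standard properties; see \cite{BB97,BH99}. It is a $3$-dimensional, locally infinite CAT(0) cube complex with vertex set $A$. We write $o$ for the vertex $1$. Each cube is labeled by a simplex of $\Lambda$, with the empty simplex labeling vertices. A full subcomplex $K\subseteq\Lambda$ determines a convex subcomplex $X_K\ni o$, the universal cover of the Salvetti complex of $K$. For a simplex $\sigma$ we have $X_\sigma=\RR^\sigma$, with origin $o$.

The link of $o$ in $X_K$ is the complex $O(K)$ obtained by replacing each vertex $v$ of $K$ by two nonadjacent vertices $v^\pm$. The simplicial map $\pi:O(K)\to K$ with $v^\pm\mapsto v$ is called the \emph{fold}.

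The action of $A$ on $X$ extends to $G$, where $t$ fixes $o$ and changes labels by $\tau$. Let $G$ act on $X\times\RR$ by $a(z,s)=(az,s)$ for $a\in A$, and $t(z,s)=(tz,s+1)$. The cubical subcomplex
\[
W=\bigcup_{k\in\ZZ}\big(AX_{M_k}\times\{k\}\big)\ \cup\ \bigcup_{k\in\ZZ}\big(AX_{L_k}\times[k,k+1]\big)
\]
is $G$-invariant and $3$-dimensional. Its vertex set is $A\times\ZZ$.

\begin{prop}\label{prop:W}
The complex $W$ is CAT(0), and $G$ acts on it freely and cocompactly. The subgroup $G_3=A\rtimes\langle t^3\rangle$ embeds in a finitely generated right-angled Artin group.
\end{prop}
\begin{proof}
The group $G$ acts simply transitively on the vertices of $W$ and preserves the orientations of the edges. Vertex links are finite. So the action is free and cocompact.

The quotient $W/A$ consists of the Salvetti complexes of the $M_k$, joined in a line by cylinders over the Salvetti complexes of the $L_k$. By van Kampen's theorem, its inclusion into $(X/A)\times\RR$ is an isomorphism on fundamental groups. Hence $W$ is simply connected.

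Let $\Lambda'$ be obtained from $\Lambda$ by coning off each $L_k$ with a new vertex $t_k$, and put $\tau t_k=t_{k+1}$. Label the edges $\{a\}\times[k,k+1]$ of $W$ by $t_k$. The complex $\Lambda'$ is flag, and
\[
M'_k=M_k\cup\Cone(L_{k-1})\cup\Cone(L_k)
\]
is a full subcomplex. The link of $(a,k)$ in $W$ is the full subcomplex of $O(M'_k)$ spanned by $t_k^+$, $t_{k-1}^-$ and the $v^\pm$ with $v\in M_k$. It is flag, so $W$ is CAT(0) by Gromov's link condition.

Every edge of $\Lambda'$ lies in some $M'_i$, and $M'_i$ meets $M'_k$ only if $|i-k|\le1$. Hence the $1$-skeleton $\Omega$ of $\Lambda'/\langle\tau^3\rangle$ is a finite simplicial graph, and it contains the $1$-skeleton of each $M'_k$ as a full subgraph. The labels define a map from $W/G_3$ to the Salvetti complex of $\Omega$ that embeds each vertex link as a full subcomplex. Such a map is a local isometry, and is therefore injective on fundamental groups \cite{HW08}.
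\end{proof}

The next lemma will detect loops.

\begin{lem}\label{lem:theta}
There is a continuous map $\theta:X\setminus\{o\}\to\Lambda$ such that, for every simplex $\sigma$ and every nonzero $z\in\RR^\sigma$, the point $\theta(z)$ has barycentric coordinates $(|z_v|/\|z\|_1)_{v\in\sigma}$.
\end{lem}
\begin{proof}
A small ball about $o$ is a Euclidean cone over $O(\Lambda)$, and the geodesic retraction of $X$ onto this ball is continuous. So sending $z$ to the initial direction of the geodesic $[o,z]$ defines a continuous map $X\setminus\{o\}\to O(\Lambda)$. Identify spherical and affine simplices by radial projection, and compose with $\pi$. The formula holds because $\RR^\sigma$ is convex in $X$.
\end{proof}

\section{The level set and its descending cones}
Our aim in this section is to describe a level set of $\chi$ up to homotopy.

Let $h_X:X\to\RR$ be the extension of $\chi|_A$ that is affine on cubes. Define $h:W\to\RR$ by $h(z,s)=h_X(z)+s$. Then $h(gw)=h(w)+\chi(g)$. Put
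\[
Y=h^{-1}(\tfrac12),\qquad W_+=h^{-1}[\tfrac12,\infty).
\]
The group $N$ acts freely and cocompactly on the $2$-complex $Y$. The elements of $N$ are the $at^{-\chi(a)}$ with $a\in A$. So $N$ acts simply transitively on the vertices of $X$, and hence on the \emph{vertical lines} $\{a\}\times\RR$ of $W$.

We use the Morse lemma of Bestvina--Brady \cite[Lemma~2.5 and its proof]{BB97} in the following form. Let $W'$ be a cubical subcomplex of $W$, and let $w\in W'$ be a vertex of height $k$. The \emph{descending star} of $w$ consists of the points of height at least $k-\frac12$ in the cubes of $W'$ with top vertex $w$. It is a cone whose base, at height $k-\frac12$, is the \emph{descending link}. The lemma says that $W'\cap h^{-1}[k-\frac12,k+\frac12]$ deformation retracts onto the union of $W'\cap h^{-1}(k-\frac12)$ and the descending stars of the vertices of height $k$. The symmetric statement holds for ascending links.

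In $W$, the ascending and descending links of $(a,k)$ are, respectively,
\[
M_k\cup\Cone(L_k)\qquad\text{and}\qquad M_k\cup\Cone(L_{k-1}).
\]

\begin{lem}\label{lem:half}
The half-space $W_+$ is contractible.
\end{lem}
\begin{proof}
Ascending links are contractible, because $L_k\to M_k$ is a homotopy equivalence. By the Morse lemma, $W_+\to h^{-1}[\frac12-j,\infty)$ is a homotopy equivalence for every integer $j\ge0$. Hence so is $W_+\to W$.
\end{proof}

For a full subcomplex $K\subseteq\Lambda$, let $X_K^-\subseteq X_K$ be the union of the negative orthants $\RR_{\le0}^\sigma$ over all simplices $\sigma$ of $K$. It is an infinite cone over $K$. Its points are the $-ry$ with $r\ge0$ and $y\in K$, where $y$ is written in barycentric coordinates, and $h_X(-ry)=-r$. Consider the cubical subcomplex
\[
W^-=\bigcup_k\big(X^-_{M_k}\times\{k\}\big)\cup\bigcup_k\big(X^-_{L_k}\times[k,k+1]\big)
\]
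of $W$, and put
\[
D=W^-\cap W_+,\qquad D_0=W^-\cap Y.
\]
Write $\Lambda_s=M_k$ if $s=k\in\ZZ$, and $\Lambda_s=L_k$ if $k<s<k+1$. Then
\begin{equation}\label{eq:D}
D=\{(-ry,s)\mid y\in\Lambda_s,\ 0\le r\le s-\tfrac12\},
\end{equation}
and $D_0$ is the subset where $r=s-\frac12$. Shrinking $r$ to $0$ deforms $D$ onto the ray $\{o\}\times[\frac12,\infty)$. Thus $D$ is contractible.

The translates of $D$ overlap in $W$. We pull them apart by forming the adjunction space
\[
\widehat W=Y\cup_{N\times D_0}(N\times D),
\]
where $(n,w)\in N\times D_0$ is attached to $nw\in Y$.

\begin{prop}\label{prop:hat}
The space $\widehat W$ is contractible.
\end{prop}
\begin{proof}
Let $\Phi:\widehat W\to W_+$ be the inclusion on $Y$ and send $(n,w)$ to $nw$. By Lemma~\ref{lem:half}, it suffices to show that $\Phi$ is a homotopy equivalence. Put $W_k=h^{-1}[\frac12,k+\frac12]$ and $\widehat W_k=\Phi^{-1}(W_k)$. We prove by induction on $k\ge0$ that $\widehat W_k\to W_k$ is a homotopy equivalence. For $k=0$, both spaces are $Y$.

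First we compute descending links in $W^-$. A vertex of $W^-$ is a pair $(z,i)$, where $z$ is a lattice point of $X^-_{M_i}$. Let $\sigma\subseteq M_i$ be the support of $z$. The descending cube at $(z,i)$ with label $\sigma'\subseteq M_i$ belongs to $W^-$ exactly when $\sigma\cup\sigma'$ is a simplex of $M_i$. Its product with $[i-1,i]$ belongs to $W^-$ exactly when $\sigma\cup\sigma'$ is a simplex of $L_{i-1}$. So the descending link is the closed star of $\sigma$ in $M_i\cup\Cone(L_{i-1})$. There are two cases.
\begin{itemize}
\item If $z\ne o$, then $\sigma$ is nonempty and the descending link is contractible.
\item If $z=o$, then the descending stars of $(z,i)$ in $W^-$ and in $W$ coincide.
\end{itemize}

Now let $k\ge1$, and let $\mathrm{St}_k$ be the descending star of $(o,k)$. Apply the Morse lemma in each copy of $D$. The stars with contractible base deformation retract to their bases. So $\widehat W_k$ deformation retracts to
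\[
\widehat W_{k-1}\cup(N\times\mathrm{St}_k).
\]
Every vertex of $W$ of height $k$ equals $n(o,k)$ for exactly one $n\in N$. So $W_k$ deformation retracts to
\[
W_{k-1}\cup\bigcup_{n\in N}n\,\mathrm{St}_k.
\]
In both spaces, one copy of the cone $\mathrm{St}_k$ is attached along its base for each $n\in N$, and the attaching maps correspond under $\Phi$. The gluing lemma for homotopy equivalences completes the induction. Passing to the union over $k$ proves the claim.
\end{proof}

\section{A two-dimensional classifying space}
We complete the proofs of Theorems~\ref{thma:main} and~\ref{thma:wild}.

The vertical line $\{o\}\times\RR$ meets $Y$ in the single point $p=(o,\frac12)$. This point has the closed neighborhood
\[
U=\big\{(z,\tfrac12-h_X(z))\ \big|\ z\in\RR^\sigma\text{ for a simplex }\sigma\subseteq L_0,\ \|z\|_1\le\tfrac14\big\}
\]
in $Y$. It is a cone with apex $p$ and base $\partial U\cong O(L_0)$. The translates $nU$, for $n\in N$, project into disjoint balls about distinct vertices of $X$, so they are pairwise disjoint. Subdivide $Y$ along the $n\,\partial U$, so that each $nU$ is a subcomplex.

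The fold extends to a map $U\to\Cone(L_0)$. Applying it in every translate of $U$ gives an equivariant quotient map
\[
q:Y\to\overline Y=Y_0\cup\big(N\times\Cone(L_0)\big).
\]
Here $Y_0$ is obtained from $Y\setminus\bigcup_n\Int(nU)$ by folding each $n\,\partial U$ onto a copy $nL_0$ of $L_0$. The map $q$ is a homotopy equivalence, since $U\to\Cone(L_0)$ is one.

By \eqref{eq:D}, the intersection $D_0\cap U$ is the part of $D_0$ where $s\le\frac34$. It is mapped homeomorphically onto $\Cone(L_0)$ by $q$. Let $T$ be the part of $D_0$ where $s\ge\frac34$. Thus
\[
D_0=T\cup_{L_0}\Cone(L_0),\qquad T\cong\{(y,s)\mid s\ge\tfrac34,\ y\in\Lambda_s\}.
\]
The space $T$ is $\Lambda_+$ with a product collar inserted at each $L_k$, $k\ge0$. Therefore the projection
\begin{equation}\label{eq:T}
T\to\Lambda_+,\qquad (y,s)\mapsto y,
\end{equation}
is a homotopy equivalence.

The telescope $T$ runs through many other translates of $U$. After folding, it can be moved out of them.

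\begin{lem}\label{lem:reroute}
The map $q|_{D_0}$ is homotopic to a map $j:D_0\to\overline Y$ with $j(T)\subseteq Y_0$. The homotopy is stationary outside the sets $T\cap nU$ with $n\ne1$, and it moves each such set within $n\Cone(L_0)$.
\end{lem}
\begin{proof}
Let $n=at^k\in N$ be nontrivial, and suppose that $T$ meets $nU$. Then $a\ne o$ and $np=(a,k+\frac12)$. Every point of $nU$ lies in the interior of a cube $c\times[k,k+1]$, where $c$ is a cube of $X$ containing $a$. Since $W^-$ is a cubical subcomplex, the point belongs to $T$ exactly when $c\subseteq X^-_{L_k}$. So $a\in X^-_{L_k}$, and $T\cap nU$ is a cone with apex $np$ over a subcomplex $F$ of $n\,\partial U$.

Use the labels to identify $n\,\partial U$ with $O(L_k)$, and $nL_0$ with $L_k$. Then $q$ restricts to the fold $O(L_k)\to L_k$. Let $\sigma\ne\emptyset$ be the support of $a\in X^-_{L_k}$. If $a\in c\subseteq X^-_{L_k}$, then $c$ lies in a negative orthant, so its label spans a simplex of $L_k$ together with $\sigma$. Hence $q(F)$ lies in the closed star of $\sigma$ in $L_k$, which is contractible.

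It follows that $q|_F$ extends to a map $T\cap nU\to nL_0$. Since $n\Cone(L_0)$ is contractible, this extension is homotopic to $q|_{T\cap nU}$ within $n\Cone(L_0)$, relative to $F$. Perform these homotopies for all $n\ne1$.
\end{proof}

Let $\Delta\subseteq\Cone(L_0)$ be the cone over the circle $\mu$, regarded as a single $2$-cell. Define
\[
E=Y_0\cup(N\times\Delta)\subseteq\overline Y.
\]
This is a $2$-complex on which $N$ acts freely and cocompactly.

\begin{thm}\label{thm:contractible}
The complex $E$ is contractible.
\end{thm}
\begin{proof}
Extend $j$ equivariantly to $N\times D_0$. Since $q$ is a homotopy equivalence and $j$ is homotopic to $q$ composed with the attaching map of $\widehat W$, we have
\[
\widehat W\simeq\overline Y\cup_j(N\times D).
\]
The map $j$ sends $N\times T$ into $Y_0$. It identifies the remaining parts $\{n\}\times(D_0\cap U)$ with the cones that are attached to $Y_0$ to form $\overline Y$. Hence $\overline Y=Y_0\cup_{N\times T}(N\times D_0)$, and
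\[
\overline Y\cup_j(N\times D)=Y_0\cup_{N\times T}(N\times D).
\]
Both $D$ and $T\cup_\mu\Delta$ are contractible complexes containing $T$; for the second, use \eqref{eq:T} and Lemma~\ref{lem:telescope}. They are therefore homotopy equivalent relative to $T$. This gives
\[
\widehat W\simeq Y_0\cup_{N\times T}\big(N\times(T\cup_\mu\Delta)\big)=E,
\]
and Proposition~\ref{prop:hat} finishes the proof.
\end{proof}

Put $E_0=E\setminus\Int\Delta$, where only the one cell $\Delta=\{1\}\times\Delta$ is removed. This is a connected subcomplex.

\begin{thm}\label{thm:onto}
There is an epimorphism $\rho:\pi_1(E_0)\to\Gamma$ sending $\partial\Delta$ to $\mu$.
\end{thm}
\begin{proof}
The only point of $Y$ that projects to $o\in X$ is $p$. So Lemma~\ref{lem:theta} gives a map
\[
\vartheta:Y\setminus\Int U\to\Lambda,\qquad (z,s)\mapsto\theta(z).
\]
By the formula in that lemma, $\vartheta$ is the fold $O(L_0)\to L_0$ on $\partial U$, and it is the projection \eqref{eq:T} on $T$.

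The subcomplexes $nU$ with $n\ne1$ are contractible, pairwise disjoint, and disjoint from $\partial U$. By the homotopy extension property, $\vartheta$ is homotopic relative to $\partial U$ to a map that is constant on each of them. That map factors as $\Theta\circ q$, where
\[
\Theta:Y_0\cup\bigcup_{n\ne1}n\Cone(L_0)\to\Lambda
\]
restricts to the inclusion on $L_0$. The domain of $\Theta$ contains $E_0$. Let $\rho$ be the induced homomorphism $\pi_1(E_0)\to\pi_1(\Lambda)=\Gamma$. It sends $\partial\Delta$ to $\mu$.

On $T$, the homotopy of Lemma~\ref{lem:reroute} stays in the domain of $\Theta$. Hence
\[
\Theta\circ j|_T\simeq\Theta\circ q|_T\simeq\vartheta|_T,
\]
and the last map induces an isomorphism $\pi_1(T)\to\Gamma$. As $j(T)\subseteq Y_0\subseteq E_0$, the homomorphism $\rho$ is onto.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thma:main} and~\ref{thma:wild}]
The kernel of an epimorphism $\chi$ from a group $G$ of type $\mathrm F_m$ to $\ZZ$ is of type $\mathrm F_m$ if and only if $\pm\chi\in\Sigma^m(G)$ \cite{Ren88}. With this, Theorem~\ref{thma:main} follows from Theorems~\ref{thm:contractible} and~\ref{thm:onto} and Proposition~\ref{prop:W}.

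The decomposition $E=E_0\cup\Delta$ and the map $\rho$ form a wild decomposition with $(B,b)=(\langle\mu\rangle,\mu)$. Every subgroup of finite index in $N$ acts freely and cocompactly on $E$. So Theorem~\ref{thm:criterion} gives Theorem~\ref{thma:wild}. The subgroup $N\cap G_3$ lies in a right-angled Artin group.
\end{proof}

\section{Closed aspherical manifolds}\label{sec:manifolds}
It remains to prove Theorem~\ref{thma:manifold}. We work in the PL category and use two known facts.

The first is that for every $n\ge4$ there is a compact contractible $n$-manifold whose boundary is not simply connected \cite{New48,Maz61}; see also \cite{Gui16}. The boundary connected sum of two copies is a compact contractible manifold $Q$ for which $B=\pi_1(\partial Q)$ is a nontrivial free product. In particular, $B$ contains an element $b$ of infinite order.

The second is Davis's reflection group trick.

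\begin{thm}[\cite{Dav83}, {\cite[Chapter~8 and Section~11.1]{Dav08}}]\label{thm:davis}
Let $V$ be a compact aspherical PL $n$-manifold with nonempty boundary. There is a closed aspherical PL $n$-manifold $\mathcal M$, tiled by finitely many copies of $V$, whose universal cover is an increasing union
\[
\widetilde V=\mathcal U_0\subseteq\mathcal U_1\subseteq\mathcal U_2\subseteq\cdots.
\]
Here $\mathcal U_{i+1}$ is obtained from $\mathcal U_i$ by attaching copies of $\widetilde V$, each along a contractible subpolyhedron of its boundary. Distinct copies of $\widetilde V$ meet only in their boundaries.
\end{thm}
In Davis's construction, $\mathcal U_i$ is the union of the chambers indexed by the elements of length at most $i$ in a right-angled Coxeter group.

We will thicken $E/N$, using $Q$ in place of the $2$-handle corresponding to $\Delta$. This moves the compact part of the wild decomposition into the interior of $\widetilde V$, where the other chambers do not reach it.

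\begin{proof}[Proof of Theorem~\ref{thma:manifold}]
The finite $2$-complex $Y_0/N$ is connected, so it is homotopy equivalent to a presentation complex. Since $n\ge4$, it is homotopy equivalent to a compact orientable $n$-manifold $V_0$ built from one $0$-handle, a $1$-handle for each generator and a $2$-handle for each relator. The dual handles have index at least $n-2\ge2$. So $\partial V_0$ is connected and $\pi_1(\partial V_0)\to\pi_1(V_0)$ is onto.

Represent $\mu$ by an embedded circle in $\partial V_0$, and $b$ by an embedded circle in $\partial Q$. Both boundaries are orientable, so both circles have neighborhoods $S^1\times D^{n-2}$. Glue along these neighborhoods to obtain
\[
V=V_0\cup_{S^1\times D^{n-2}}Q.
\]
Since $Q$ is contractible, attaching it has the same effect on the homotopy type as attaching a disk along $\mu$. Hence $V\simeq E/N$, and $V$ is aspherical. Let $\mathcal M$ be the closed manifold given by Theorem~\ref{thm:davis}.

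Fix a lift of $Q$ to $\widetilde V$, again denoted by $Q$. Let $V_1$ be the closure of $\widetilde V\setminus Q$. It is the union of the preimage of $V_0$, which is equivariantly homotopy equivalent to $Y_0$, and all the other lifts of $Q$. So $V_1\simeq E_0$, and the core circle of $V_1\cap Q$ corresponds to $\partial\Delta$.

Let $C_0\subseteq\Int Q$ be the complement of an open collar of $\partial Q$. Then
\[
\widetilde V\setminus\Int C_0=V_1\cup_{S^1\times D^{n-2}}\big(\partial Q\times[0,1]\big).
\]
By van Kampen's theorem and Theorem~\ref{thm:onto}, there is an epimorphism
\[
\pi_1(\widetilde V\setminus\Int C_0)\to\Gamma*_{\mu=b}B=\Gamma(B,b)
\]
that maps the image of $\pi_1(\partial C_0)$ onto $B$.

The space $\mathcal U_{i+1}\setminus\Int C_0$ is obtained from $\mathcal U_i\setminus\Int C_0$ by attaching contractible polyhedra along contractible subpolyhedra. Therefore
\[
\widetilde V\setminus\Int C_0\to\widetilde{\mathcal M}\setminus\Int C_0
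\]
is a homotopy equivalence. Triangulate $\mathcal M$ so that $C_0$ is a subcomplex of the lifted triangulation. Then
\[
\widetilde{\mathcal M}=(\widetilde{\mathcal M}\setminus\Int C_0)\cup C_0
\]
is a wild decomposition.

Claim~2 follows from Lemma~\ref{lem:Gamma}, since $C_0\cong Q$ and $\partial C_0$ is bicollared. Claim~3 follows from Theorem~\ref{thm:criterion}, applied to $\widetilde{\mathcal M}$ and to its $2$-skeleton.

For claim~1, take the finite subcomplex $C$ from the first part of the proof of Theorem~\ref{thm:criterion}. That argument uses only the continuity of $f$. If a compact simply connected subpolyhedron $K$ contained $C$, the inclusion $K\to\widetilde{\mathcal M}$ would be a map of the kind excluded there.
\end{proof}

\end{document}
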